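\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bar}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Tmat}{\mathcal{T}_{\mathrm{mat}}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\OPT}{OPT}
\allowdisplaybreaks

\title{Cascading Barriers for Faster Tall LPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

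\begin{abstract}
We solve linear programs with $n$ variables and $d\le n$ equality constraints to high accuracy in time $O^*(nd+d^{9/4})$. Since $9/4$ is the value of the matrix multiplication exponent $\omega$, this is the cost of reading a dense input and inverting one $d\times d$ matrix. The previous bounds for dense programs were $O^*(n^{9/4})$ and $\wt O(nd+d^{5/2})$. For sparse inputs, the term $nd$ can be replaced by $\sqrt d\cdot\nnz(A)$.

The algorithm is a recursive interior point method in which each level adds a barrier of its own. Its data structure keeps Gaussian samples whose covariance is the inverse Hessian, and updates them exactly without applying the inverse to the new constraints.
\end{abstract}

\section{Introduction}

\emph{Inverse maintenance} is the problem of solving a long sequence of linear systems in a $d\times d$ matrix $H=\sum_{j=1}^n w_ja_ja_j^\top$ whose weights change slowly. Fast solutions \cite{cls19,lsz19,b20,jswz21} tabulate the products $a_i^\top H^{-1}a_j$ and apply Woodbury's identity to the table. This works when there are $O(d)$ possible update vectors. When $n\gg d$ the table is too expensive, and an update may bring a vector that has not been used before. Applying $H^{-1}$ to it costs $d^2$. An interior point method (IPM) can meet such vectors in each of its $\sqrt d$ iterations, for a total of $d^{5/2}$. We show how to avoid this cost.

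\paragraph{Inverse maintenance in linear programming.}
Consider $\min_{Ax=b,x\ge0}c^\top x$ with $A\in\R^{d\times n}$. For $d=\Omega(n)$, Jiang, Song, Weinstein and Zhang \cite{jswz21} obtained the running time
\[
O^*(n^\omega+n^{5/2-\alpha/2}+n^{2+1/18}),
\]
where $\alpha$ is the dual exponent of matrix multiplication. Song \cite{s26} has since removed the last two terms. It is also now known that $\omega\le9/4$ \cite{o26a} and $\alpha\ge1/2$ \cite{u26}, and a matching lower bound on $\omega$ has been announced \cite{o26b}. So nearly square programs are solved in matrix multiplication time.

Without the hypothesis $d=\Omega(n)$, the best bounds that depend on the rank are $\wt O(nd+d^{5/2})$ \cite{bll21} and $\wt O(\sqrt{\nnz(A)nd}+d^{5/2})$ \cite{s26}. We drop the hypothesis and replace $d^{5/2}$ by $d^{9/4}$.

\begin{theorem}[Main result, informal statement of Theorem~\ref{thm:main}]\label{thm:informal}
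For all $d\le n$, a randomized algorithm solves $\min_{Ax=b,x\ge0}c^\top x$ to relative accuracy $\delta$ in time
\[
O^*\big(\min\{nd,\ \sqrt d\cdot\nnz(A)\}+d^{9/4}\big)\cdot\log(n/\delta).
\]
\end{theorem}

Here $O^*$ hides a factor $(n\log(n/\delta))^{\varepsilon}$ for an arbitrarily small constant $\varepsilon>0$. For dense programs this is a polynomial improvement whenever $n=d^{\,t}$ with $1<t<3/2$. At $n=d^{5/4}$, for example, the time falls from $d^{5/2}$ to $d^{9/4}$, which is the size of the input.

\paragraph{What remains open.}
The ideal bound is $\wt O(\nnz(A)+d^\omega)$, posed as an open problem in \cite{s26}. For programs in standard form, Theorem~\ref{thm:informal} reaches it up to the factor in $O^*$ when $A$ is dense, when $n\le d^{5/4}$, or when $\nnz(A)\le d^{7/4}$. We do not reach it in general, and for very tall sparse matrices the bound of \cite{s26} remains better. The algorithms of \cite{bll21,s26} also allow upper bounds on all variables, which we do not treat.

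\paragraph{Organization.}
Section~\ref{sec:idea} describes the recursion. Section~\ref{sec:background} reviews earlier work and the tools we take from it. Section~\ref{sec:overview} states the formal theorem and outlines its proof. The complete proofs are in the Appendix: preliminaries in Section~\ref{sec:prelim}, the optimization method in Section~\ref{sec:opt}, the data structure in Section~\ref{sec:ds}, and their combination in Section~\ref{sec:combine}.

\section{Path following via cascading barriers}\label{sec:idea}

We work in the dual space $\R^d$. A \emph{call of scale $k$} receives a linear function plus a weighted logarithmic barrier on a sparse set of constraints. We refer to the barrier terms as \emph{springs}. The call must lower its objective by $k$ or nearly minimize it, and no slack may shrink by more than a small fraction. It is promised a \emph{margin}: every one of the $n$ constraints, with or without a spring, has small leverage with respect to the Hessian of the springs.

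\paragraph{The recursion.}
Fix $B=n^{\varepsilon_0}$ for a small constant $\varepsilon_0$. A call switches on its linear term in $\wt O(B)$ stages and delegates its steps to $\wt O(B)$ children of scale $k/B^2$. A short telescoping argument shows that a child's gain of $k/B^2$ is worth about $k/B$ to the parent. Starting from $k\approx d$, there are therefore about $\sqrt{d/k}$ calls of scale $k$, and the depth is constant. A leaf takes one Newton step.

\paragraph{Restoring the margin.}
When slacks grow, springs go soft and other constraints acquire large leverage. Each call therefore adds a log-determinant barrier of its own, which gives weight to those constraints. The total weight needed is only $\wt O(k)$. A child receives a fresh sample of this weight as new springs, so its Hessian differs from its parent's in rank about $k$.

Every call optimizes a function that was fixed before it started, and the parent checks nothing about how the child found its answer. In particular, old samples never have to remain representative of the full set of constraints.

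\section{Background}\label{sec:background}

\subsection{Recent developments in LP solvers}

Table~\ref{tab:history} lists the bounds closest to ours.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|}\hline
{\bf Reference}&{\bf Running time}\\\hline
\cite{ls15}&$\sqrt d\cdot\nnz(A)+d^{5/2}$\\\hline
\cite{cls19,lsz19,b20}&$n^\omega+n^{5/2-\alpha/2}+n^{2+1/6}$\\\hline
\cite{jswz21}&$n^\omega+n^{5/2-\alpha/2}+n^{2+1/18}$\\\hline
\cite{blss20}&$nd+d^3$\\\hline
\cite{bll21}&$nd+d^{5/2}$\\\hline
\cite{s26}&$n^\omega$ for $n=O(d)$, and $\sqrt{\nnz(A)nd}+d^{5/2}$\\\hline
This paper&$\min\{nd,\sqrt d\cdot\nnz(A)\}+d^{9/4}$\\\hline
\end{tabular}
\caption{Subpolynomial factors and the dependence on accuracy are omitted.}\label{tab:history}
\end{table}

\subsection{Optimization: weighted barriers}

Log-determinant barriers go back to Vaidya \cite{v96}. Ours is a variant of the Lewis weight barrier of Lee and Sidford \cite{ls19}, who obtained $\wt O(\sqrt d)$ iterations. We compute its weights by adapting the averaging argument of Cohen, Cousins, Lee and Yang \cite{ccly19}. Optimizing a sparsified local model is the approach of \cite{jlls24} to $\ell_p$ regression. The outer loop repeats the objective constraint as Renegar does \cite{r88}, and it uses the $\ell_1$ sampling argument of Talagrand and of Cohen and Peng \cite{cp15}.

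\subsection{Data structures: lazy updates and sketching}

Batching low-rank updates through rectangular matrix multiplication is due to \cite{cls19}. Precomputed sketches of the inverse, each used once, appear in \cite{lsz19}. The idea of several levels of updates comes from \cite{jswz21}. Detecting changed slacks with heavy hitter sketches is from \cite{blss20}. Our sampler rests on the classical formula for conditioning a Gaussian, and our Newton step is a form of the iterative Hessian sketch \cite{pw16} with noisy residuals.

\section{Detailed Technical Overview}\label{sec:overview}

Let $\ov\omega:=\max\{\omega,\ 5/2-\alpha/2,\ 9/4\}$. By \cite{o26a,u26} we have $\ov\omega=9/4$. No other part of the proof depends on these two papers. We write $\|A\|_1=\sum_{i,j}|A_{ij}|$ and count an empty column as one nonzero entry.

\begin{theorem}[Main result]\label{thm:main}
Fix $\varepsilon>0$. Let $\min_{Ax=b,x\ge0}c^\top x$ be a feasible linear program with $A\in\R^{d\times n}$, $d\le n$, and optimum $\OPT$. Suppose every feasible $x$ has $\|x\|_1\le R$. For $\delta\in(0,1/2]$, a randomized algorithm outputs $x\ge0$ which, with probability at least $1-1/n$, satisfies
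\[
c^\top x\le\OPT+\delta\|c\|_\infty R,\qquad \|Ax-b\|_1\le\delta(R\|A\|_1+\|b\|_1).
\]
Its running time is
\[
O\Big(n^{\varepsilon}\big(\min\{nd,\sqrt d\cdot\nnz(A)\}+d^{\ov\omega}\big)\log^{1+\varepsilon}(n/\delta)\Big).
\]
\end{theorem}

\subsection{The outer loop}

The outer loop keeps the iterate central in an $\ell_1$ sense. It repeatedly maximizes a concave reward that behaves like the entropy of the slacks. This reward is a sum of logarithms, so one root call maximizes it. Its curvature also controls the constraints that have no spring: a step of local norm $1$ changes the $n$ slacks by $\wt O(n/\sqrt d)$ in total. Hence a call of scale $k$ disturbs only about $n\sqrt{k/d}$ constraints, and reading them costs $n\sqrt{dk}$.

\subsection{The data structure}

Calls of scale $k\ge\sqrt d$ can afford to update the inverse. A call of smaller scale keeps an old inverse $Q^{-1}$ and stores a point $y$ as $Qy$. It estimates slacks with about $\sqrt{dk}$ Gaussian samples of covariance $Q^{-1}$.

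The difficulty is a set $U$ of new constraints, for which $Q^{-1}U$ is unknown. We observe the samples through $U$ with added noise, and take linear combinations that cancel the observations. The results have covariance exactly $(Q+UU^\top)^{-1}$. The complementary combinations reveal which constraints gain leverage when springs soften.

\subsection{Putting it all together}

Table~\ref{tab:cost} shows the three costs. Each is multiplied by the number $\sqrt{d/k}$ of calls of scale $k$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|}\hline
{\bf Work}&{\bf Per call of scale $k$}&{\bf Total}\\\hline
Finding and reading constraints&$n\sqrt{dk}$&$nd$\\\hline
Processing samples&$\sqrt{dk}\cdot d^{\omega-1}$&$d^\omega$\\\hline
Updating the inverse, only for $k\ge\sqrt d$&$\Tmat(d,d,k)$&$d^{\ov\omega}$\\\hline
\end{tabular}
\caption{Costs of one root call, up to a factor $B^{O(1)}$.}\label{tab:cost}
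\end{table}

\appendix
\section*{Appendix}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model and notation.}
We count exact operations on reals, including $\exp$, $\log$, and uniform and Gaussian draws. We write $\|x\|_M^2=x^\top Mx$ and $\hub(t)=\min\{t^2,|t|\}$. The cost of multiplying an $a\times b$ by a $b\times c$ matrix is $\Tmat(a,b,c)$. In estimates, $c>0$ is an absolute constant that may change from line to line.

\paragraph{Parameters.}
Fix $\varepsilon_0\in(0,1/100)$. Let $N=20n+\lceil\log(1/\delta)\rceil$, increased if necessary to exceed a constant depending on $\varepsilon_0$. Put
\[
\rho=\log^{-2}N,\quad \kappa=\log^6N,\quad P=\log^8N,\quad B=\lceil N^{\varepsilon_0}\rceil,\quad \epsilon=B^{-4},\quad \beta=B^{20}.
\]
Calls at depth $\ell$ have scale $k_\ell=k_0B^{-2\ell}$, where $k_0=d\log^{10}N$. The leaves are at the first depth $L$ with $k_L\le1/B$. Thus $L=O(1/\varepsilon_0)$ and $k_L>B^{-3}$.

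Constants in $O(\cdot)$, and the powers of $\log N$ hidden by $\wt O(\cdot)$, may depend on $\varepsilon_0$. The notation $\wh O(\cdot)$ hides a factor $B^C$ with $C$ an \emph{absolute} constant. Each probabilistic claim below holds, conditionally on the past, with probability $1-N^{-C}$ for any desired constant $C$. We use $N^{O(1)}$ such claims and assume that all of them hold.

\begin{fact}[Standard estimates]\label{fact:std}
\leavevmode
\begin{enumerate}
\item \textup{(Matrix Chernoff \cite{t12})} In a sum of positive semidefinite terms, keep each rank-one term independently, with probability at least the minimum of $1$ and $C\eta^{-2}\log N$ times its leverage score. Divide it by that probability. The result is within $1\pm\eta$ of the sum.
\item Let $\wh M=\frac1D\sum_{q=1}^Dz_qz_q^\top$ for independent $z_q\sim\N(0,M)$. For fixed $a,f$ we have $|a^\top(\wh M-M)f|\le\wt O(\|a\|_M\|f\|_M/\sqrt D)$. On a fixed subspace of dimension $r\le D$, the quadratic forms agree within $1\pm\wt O(\sqrt{r/D})$.
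\item If $M=\sum_iM_i\succ0$ with $M_i\succeq0$, then $\log\det\sum_ie^{t_i}M_i\ge\log\det M+\sum_it_i\tr(M^{-1}M_i)$. (The left side is convex in $t$ by Cauchy--Binet.)
\end{enumerate}
\end{fact}

\begin{fact}[Lewis and John weights \cite{cp15,ccly19,clm15}]\label{fact:lewis}
Given nonzero $a_1,\dots,a_n$ spanning $\R^d$, one can compute in time $\wh O(\nnz+d^\omega)$ weights $\lambda>0$ and $\xi\ge0$, each of sum $O(d)$, such that for all $j$
\[
a_j^\top\Big(\sum_ia_ia_i^\top/\lambda_i\Big)^{-1}a_j\le O(\lambda_j^2),\qquad a_j^\top\Big(\sum_i\xi_ia_ia_i^\top\Big)^{-1}a_j\le2.
\]
\end{fact}

\begin{fact}[Nearly square programs \cite{cls19,jswz21}]\label{fact:square}
For a program with $n$ variables and no redundant constraints, the two inequalities of Theorem~\ref{thm:main} can be achieved in expected time $(n^\omega+n^{5/2-\alpha/2}+n^{2+1/6})n^{o(1)}\log(n/\delta)$.
\end{fact}

\begin{lemma}[Scalar inequalities]\label{lem:scalar}
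\leavevmode
\begin{enumerate}
\item For $x>-1$ and $0<t\le1/2$,
\[
\log(1+tx)-t\log(1+x)\ge c\big(t\hub(\log(1+x))+\hub(\log(1+tx))\big).
\]
\item For $-1/2\le x\le N^3$ and $t=2/P$, we have $\frac1{2\kappa}\big((1+tx)^{-2\kappa}-1\big)\le-t\log(1+x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf Part 1.} Let $\varphi(z)=\log(1+z)-z/(1+z)$, so $\varphi(z)\ge\hub(\log(1+z))/e$. The left side equals $t\int_t^1\varphi(sx)s^{-2}\,ds$. As $\varphi(sx)$ increases with $s$, this is at least $\varphi(tx)/2$. The part of the integral over $[1/2,1]$ contributes $2t\log\cosh(\frac12\log(1+x))\ge ct\hub(\log(1+x))$. Average the two bounds.

{\bf Part 2.} If $\kappa t|x|\le1/36$, the left side is at most $-tx+9\kappa t^2x^2$. Since $x-\log(1+x)\ge\hub(x)/4\ge9\kappa tx^2$, the claim follows. Otherwise $x>0$ and the left side is at most $-c/\kappa$, while the right side is at least $-O(1/(\kappa\log N))$.
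\end{proof}

\section{Optimization}\label{sec:opt}

This section proves that the recursion is correct (Theorem~\ref{thm:solve}) and that few root calls solve a linear program (Lemma~\ref{lem:outer}). The lemmas of Sections~\ref{sec:opt} and~\ref{sec:ds} form one induction over the execution: each may use the others for earlier steps and for calls that have returned.

\subsection{Definitions}

\begin{definition}[Instance]\label{def:instance}
An instance consists of rows $a_j\in\R^d$, a vector $g\in\R^d$, and a list of springs. Spring $i$ lies on a row, which we also call $a_i$. It has a weight $w_i\ge1/\beta$, an offset $b_i=1\pm O(\rho)$, and a function $f_i$ with
\[
f_i''(t)=(1\pm O(\rho))\,w_i/(b_i+t)^2\qquad\text{for }t>-b_i.
\]
For a point $y$ put $u_j=a_j^\top y$ and $v_j=\log(1+u_j)$. With $E_i(t)=f_i(t)-f_i(0)-f_i'(0)t$, define
\[
E(y)=\sum_iE_i(u_i),\quad m(y)=g^\top y+E(y),\quad J(y)=\sum_iw_i\hub(v_i),\quad H=\sum_iw_ia_ia_i^\top,
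\]
and $\D=\{y:u\ge-1/4\}$. We require the \emph{margin} condition $\|a_j\|_{H^{-1}}^2\le\Gamma$ for all $j$, where $1\le\Gamma\le\wt O(1)$ depends only on the depth.
\end{definition}

The basic example of a spring is $-w_i\log(1+t)$. On $\D$ we have $E\ge cJ$, and $m+\frac12\sum_iw_iv_i$ is convex. So Lemma~\ref{lem:scalar}(1) gives
\begin{equation}\label{eq:jensen}
m(ty)\le t\,m(y)-c\big(tJ(y)+J(ty)\big)\qquad(y\in\D,\ 0<t\le1/2).
\end{equation}

\begin{definition}[Root instance]\label{def:root}
A root instance has $\wt O(n)$ rows and $\wh O(d)$ springs, with $g=-\sum_iw_ia_i$ and $\sum_iw_i\le N^5$. Moreover, every $y$ with $u>-1$ satisfies $\|u\|_\infty\le N^{3/2}$ and
\begin{equation}\label{eq:spread}
\sum_j|a_j^\top x|\le\wt O(n/\sqrt d)\Big(\sum_i\frac{w_i(a_i^\top x)^2}{(1+u_i)^2}\Big)^{1/2}\qquad\text{for all }x\in\R^d.
\end{equation}
\end{definition}

\begin{definition}[Valid answer]\label{def:answer}
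Let $m^*=\min\{m(y):u\ge-\rho\}\le0$. A valid answer at scale $k$ is a point $\Delta$ with $u(\Delta)\ge-\rho-\rho^2$, together with one of two labels:
\[
\textsf{large}:\ m(\Delta)-\rho J(\Delta)\le-k,\qquad\quad \textsf{done}:\ m(\Delta)-\rho J(\Delta)\le m^*+k/B.
\]
For a leaf we replace $m^*$ by $m^*/4$.
\end{definition}

\subsection{The barrier}

Let $\chi(t)$ equal $0$ for $t\le1$, $(t-1)^2/2$ for $1\le t\le2$, and $t-3/2$ for $t\ge2$. It is convex, and $0\le\chi',\chi''\le1$. For a vector $v$ with entries in $[-0.33,3\log N]$ define
\[
H(v)=\sum_iw_ie^{-2\chi(v_i)}a_ia_i^\top,\qquad \ov a_j=\frac{e^{-v_j}}{4\sqrt\Gamma}\,a_j.
\]
Then $H/N^6\preceq H(v)\preceq H$ and $\|\ov a_j\|_{H^{-1}}^2\le1/8$. Also $H(v)$ is within a constant factor of $\sum_iw_ie^{-2v_i}a_ia_i^\top$. Put
\begin{align*}
\Lambda(v)&=\min_{M\succ0}\Big\{-\log\det M+\tr(MH(v))-d+\frac1\kappa\sum_j(\ov a_j^\top M\ov a_j)^\kappa\Big\},\\
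W(v)&=\sum_j\big((1-\rho-\rho^2/2)e^{-v_j}\big)^\kappa,\qquad
\Bar(v)=\frac\rho{16\Gamma}\big(\Lambda(v)-\log\det H\big)+W(v).
\end{align*}
We also view these as functions of $y$. The term $\Lambda$ restores margins, and $W$ is a wall that keeps the slacks from shrinking. For $\gamma\ge0$ let
\[
H_\gamma=H(v)+\sum_j\gamma_j\ov a_j\ov a_j^\top,\qquad \ell_j=\|\ov a_j\|^2_{H_\gamma^{-1}},\qquad \pi_j=\gamma_j^{\kappa/(\kappa-1)}.
\]
Young's inequality and $-\log\det M+\tr(MH_\gamma)-d\ge\log\det H_\gamma$ give
\begin{equation}\label{eq:dual}
\Lambda(v)\ge\log\det H_\gamma-(1-1/\kappa)\|\pi\|_1.
\end{equation}

\begin{lemma}[Size of the barrier]\label{lem:size}
On $\D$ we have $W-\rho J\le\Bar\le W+N^{-10}$. If $u\ge-\rho$ then $W\le N^{-10}$. If $W\le N^3$ then $u\ge-\rho-\rho^2$.
\end{lemma}
\begin{proof}
For the upper bound take $M=H^{-1}$. For the lower bound, \eqref{eq:dual} with $\gamma=0$ and Fact~\ref{fact:std}(3) give $\Lambda\ge\log\det H-2\Gamma\sum_iw_i\chi(v_i)$, and $\chi\le\hub$. The claims about $W$ follow from $\kappa\rho^2=\log^2N$.
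\end{proof}

\subsection{The recursive algorithm}

Algorithm~\ref{alg:solve} uses the following operations, which Section~\ref{sec:ds} implements. Let $y$ be the current point of a call of scale $k$, and let $\eta_k=B^{-10}(k/d)^{1/4}$.
\begin{itemize}
\item \textsc{Evaluate} gives access to a vector $\wt u$ with $\|\wt u-u\|_\infty\le\eta_k$, and lists the rows with $|\wt u_j|\ge\rho/2$. We put $\wt v=\log(1+\wt u)$.
\item \textsc{Candidates} returns a set containing every $j$ with $\|a_j\|^2_{H(\wt v)^{-1}}\ge3\Gamma$.
\item \textsc{Leverage} takes $H'$ equal to $H(\wt v)$ plus $\wh O(k)$ rank-one terms. It estimates $\|a_j\|^2_{H'^{-1}}$ within $1\pm\epsilon$ for all listed and candidate rows.
\item \textsc{Newton}, used at leaves, returns $\wt\nu=(1\pm0.01)\nu$, where $\nu=\|g\|_{H^{-1}}$, and $x$ with $\|x-H^{-1}g\|_H\le0.01\nu$.
\end{itemize}

\begin{algorithm}[ht]
\caption{\textsc{Solve}(instance, $k$)}\label{alg:solve}
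\begin{algorithmic}[1]
\If{$k\le1/B$}
\State run \textsc{Newton}; \Return $(-\sqrt k\,x/\wt\nu,\textsf{large})$ if $\wt\nu\ge3\sqrt k$, and $(-x,\textsf{done})$ otherwise
\EndIf
\State $y\leftarrow0$, \ $\theta\leftarrow0$, \ $\mathrm{count}\leftarrow0$
\For{each of $\lceil B\log^2N\rceil$ stages}
\State $\theta\leftarrow\theta+(1-\theta)/B$
\Repeat
\State run \textsc{Evaluate}; let $\wt W$ be the sum of the terms of $W(\wt v)$ over listed rows
\State {\bf if} $\wt W\ge4k$ or $\mathrm{count}\ge4PB$ {\bf then} \Return $(y,\textsf{large})$
\State compute $\xi$ (Lemma~\ref{lem:sandwich}) and build the child
\State $(\Delta,\mathrm{label})\leftarrow\textsc{Solve}(\text{child},k/B^2)$
\State $y\leftarrow y+\Delta/P$; increase count by $1$ if the label is \textsf{large}
\Until{this stage has received $\lceil\log^{12}N\rceil$ labels \textsf{done}}
\EndFor
\State \Return $(y,\textsf{done})$
\end{algorithmic}
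\end{algorithm}

\paragraph{Building the child.}
First round $\xi$. Let $\wh\xi_j=\xi_j$ if $\xi_j\ge1/\beta$. Otherwise let $\wh\xi_j$ be $1/\beta$ with probability $\beta\xi_j$, and $0$ with the remaining probability. Let $r_j=1+\wt u_j$ if $\wt u_j\ge\rho$, and $r_j=1$ otherwise. The child has rows $a_j/r_j$ and objective
\begin{equation}\label{eq:child}
m'(\Delta)=\theta g^\top\Delta+\sum_i\big(E_i(\ov u_i+a_i^\top\Delta)-E_i(\ov u_i)\big)-\sum_j\wh\xi_j\log\Big(1+\frac{a_j^\top\Delta}{1+\wt u_j}\Big).
\end{equation}
Its springs are the old ones, with unchanged weights, and a new one for each $\wh\xi_j>0$. Its linear term is $\nabla m'(0)$. Primes denote quantities of the child. Two conventions serve the data structure.

\emph{Provisional springs.} A spring created by a call of scale below $\sqrt d$ is provisional. We set $\ov u_i=\wt u_i$ for these, and $\ov u_i=u_i$ for all other springs.

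\emph{Flattening.} If $k\ge\sqrt d>k/B^2$, we replace each old spring $f$ of the child, of weight $w$, by
\[
f(t)+\zeta\big(t/(2L\rho)\big)\big(f(0)+f'(0)t+wt^2/2-f(t)\big).
\]
Here $\zeta$ is a fixed $C^2$ cutoff equal to $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. The spring becomes quadratic on $|t|\le2L\rho$. Its value changes by $O(\rho)w\min\{t^2,1\}$, and its second derivative changes by a factor $1\pm O(\rho)$.

\begin{theorem}[Correctness of \textsc{Solve}]\label{thm:solve}
Started on a root instance at scale $k_0$, every call receives an instance and returns a valid answer.
\end{theorem}

We prove this in Section~\ref{sec:path}. In a call of scale $k>1/B$, the error unit is $\tau:=k/B^3$.

\begin{lemma}[Invariants]\label{lem:inv}
In a call of scale $k$ the following hold.
\begin{enumerate}
\item The springs have the curvature required in Definition~\ref{def:instance}. On $\D$ we have $u\le N^2$ and $|g^\top y|+E(y)\le N^{O(1)}$.
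\item For $y\in\D$ and all $x$, we have $\sum_j|a_j^\top x|\le\wt O(n/\sqrt d)\|x\|_{H(v)}$. The same holds with the root's rows on the left.
\item Every iterate is a combination, with coefficients in $[0,1]$, of the answers of $\wt O(\sqrt{k/k_L})$ leaves. It satisfies $\sum_iw_iv_i^2\le\wt O(k)$ and $\|u\|_1\le\wt O(n\sqrt{k/d})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Iterates satisfy $u\ge-2\rho$ (Section~\ref{sec:path}), so $r_j=(1\pm O(\rho))(1+u_j)$. The new offset of an old spring is $(b_i+\ov u_i)/r_i=1\pm O(\rho)$. This gives the curvature claim.

Let $y^\circ$ be the sum of the current iterates of the call's ancestors. By induction on depth, row $j$ is the root's row $a_j^{\rm root}$ divided by a number that is at least $1$ and equals $(1\pm O(\rho))(1+a_j^{\rm root}\cdot y^\circ)$. For $y\in\D$, the point $y^\circ+y$ therefore has $u^{\rm root}>-1$, and Definition~\ref{def:root} applies to it. The vector $g$ is a combination of root rows with coefficients $N^{O(1)}$. This proves Part 1. Part 2 follows from \eqref{eq:spread}, because the call contains all the root's springs.

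A call has $\wt O(B)$ children, which gives the number of leaves. A leaf's answer has $\|\Delta\|_H\le4\sqrt{k_L}$, so $\sum_iw_iv_i^2=O(k_L)$ there. Part 2 at the leaves and the triangle inequality bound $\|u\|_1$. Finally, a step $\Delta/P$ changes $v_i$ by at most $2|v_i'(\Delta)|$. So $(\sum_iw_iv_i^2)^{1/2}$ is at most twice the sum of the same quantities over the children, which is $\wt O(B\cdot\sqrt k/B)$.
\end{proof}

\subsection{Computing the weights}

\begin{lemma}[Weights]\label{lem:weights}
Let $K=\sum_{i:v_i>1}w_i\le N^2$, and let $C$ contain every $j$ with $\|\ov a_j\|^2_{H(v)^{-1}}>1/2$. There is $\gamma\ge0$ supported on $C$ such that
\begin{enumerate}
\item $\gamma\le2\pi$, \ $\|\pi\|_1\le\wt O(K)+N^{-10}$, and $\ell_j\le3$ for all $j$;
\item $\sum_j\big(|\ell_j^\kappa-\pi_j|+|\gamma_j\ell_j-\pi_j|\big)\le\wt O(\epsilon K)+N^{-10}$.
\end{enumerate}
At an iterate of Algorithm~\ref{alg:solve}, it can be computed with one use of \textsc{Candidates} and $\wh O(1)$ uses of \textsc{Leverage}.
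\end{lemma}
\begin{proof}
Rows outside $C$ have $\ell_j\le1/2$, so they contribute negligibly. For $j\in C$ start from $\pi_j=N^{-20}$. Put $x_j=\ell_j/\pi_j^{1/\kappa}$, and let $\wt x_j$ be an estimate within $1\pm O(\epsilon)$. Repeat
\[
\pi_j\leftarrow\max\Big\{N^{-20},\ \pi_j\Big(\frac{1+\wt x_j}2\Big)^\rho\Big\},\qquad\gamma_j\leftarrow\pi_j^{1-1/\kappa}
\]
for $\lceil\epsilon^{-1}\log^4N\rceil$ rounds. Output the average of the vectors $\gamma$ at the start of the rounds. The floor $N^{-20}$ ensures $\gamma\le2\pi$.

\emph{Total weight.} Let $\Sigma(\gamma)=\sum_j\gamma_j\ell_j=d-\tr(H(v)H_\gamma^{-1})$. Replacing $H(v)$ by the larger matrix $H$ inside $H_\gamma$ shows
\[
\Sigma(\gamma)\le\tr\Big(\big(H-H(v)+\sum_j\gamma_j\ov a_j\ov a_j^\top\big)H^{-1}\Big)\le\Gamma K+\|\pi\|_1/4.
\]
We have $((1+x)/2)^\rho\le1+\rho(x-1)/2$ and $\pi_jx_j=\gamma_j\ell_j$. Hence
\begin{equation}\label{eq:mass}
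\|\pi^{\rm new}\|_1\le(1-\rho/2)\|\pi\|_1+(\rho/2)(1+O(\epsilon))\Sigma(\gamma)+N^{-18}.
\end{equation}
By induction $\|\pi\|_1\le2\Gamma K+N^{-15}$ in every round.

\emph{The average.} Since $(1+x)/2\ge\sqrt x$, a round increases $\log\pi_j$ by at least $\frac\rho2\log\wt x_j$. The total increase is $O(\log N)$, so the average of $\log x_j$ over the rounds is at most $O(\epsilon)$. Now $1/\ell_j=\min\{\|z\|_{H_\gamma}^2:\ov a_j^\top z=1\}$ is concave in $\gamma$. Thus $\log x_j=\log\ell_j-\frac1{\kappa-1}\log\gamma_j$ is convex in $\gamma$, and the output has $x_j\le1+O(\epsilon)$. This proves Part 1.

Next average \eqref{eq:mass} over the rounds. As $\|\pi\|_1$ is convex in $\gamma$ and $\Sigma$ is concave, the output satisfies $\sum_j\pi_j\le(1+O(\epsilon))\sum_j\pi_jx_j+N^{-15}$. Together with $x_j\le1+O(\epsilon)$, this gives $\sum_j\pi_j|1-x_j|\le O(\epsilon)\|\pi\|_1+N^{-15}$. Part 2 follows from $\ell_j^\kappa=\pi_jx_j^\kappa$ and $|x_j^\kappa-1|\le2\kappa|x_j-1|$.

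\emph{Implementation.} At an iterate $K=\wt O(k)$. Using $\wt v$ for $v$ changes each $\ell_j$ by a factor $1\pm O(\eta_k)$, which is within the allowed error. The output of \textsc{Candidates} is a valid $C$, since the required rows have $\|a_j\|^2_{H(v)^{-1}}\ge4\Gamma$. In the first round $\gamma$ has negligible effect on $H_\gamma$. Since $x_j\le N^{O(1)}$, a round changes each $\gamma_j$ by a factor of at most $2$. So the previous round's estimates bound the current scores $\gamma_j\ell_j$ within a constant factor, and they sum to $\wt O(k)$. By Fact~\ref{fact:std}(1), $\wh O(k)$ sampled terms approximate $H_\gamma$ within $1\pm\epsilon$. For the output $\gamma$, use the bounds $3\gamma_j$ instead.
\end{proof}

\begin{lemma}[Two-sided model of the barrier]\label{lem:sandwich}
At an iterate $y$ with $W\le O(k)$, we can compute $\xi\ge\frac\rho{8\Gamma}\pi$ with $\|\xi\|_1\le\wt O(k)$ and the following properties. For $z\in\D$ and $\partial=v(z)-v(y)$,
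\begin{align}
\Bar(z)-\Bar(y)&\ge-\xi^\top\partial-O(\rho)\sum_iw_i\hub(\partial_i)-\tau,\label{eq:lower}\\
\Bar(z)-\Bar(y)&\le\sum_j\frac{\xi_j}{2\kappa}\big(e^{-2\kappa\partial_j}-1\big)+\tau\qquad\text{if }\partial\ge-1/\kappa.\label{eq:upper}
\end{align}
\end{lemma}
\begin{proof}
Take $\gamma$ from Lemma~\ref{lem:weights}, and let $W_j$ be the $j$-th term of $W(y)$. The leverage score of spring $i$ in $H_\gamma$ is $\sigma_i=w_ie^{-2\chi(v_i)}\|a_i\|_{H_\gamma^{-1}}^2\le O(\Gamma)w_i$. Define
\[
\xi_j^*=\frac\rho{8\Gamma}\Big(\pi_j+\chi'(v_j)\sum_{i\text{ on row }j}\sigma_i\Big)+\kappa W_j.
\]
Obtain $\xi$ from $\xi^*$ by using $\wt v$ and estimates of $\sigma_i$, and dropping the last two terms on unlisted rows. Only springs with $v_i>1/2$ matter, and they have total weight $\wt O(k)$. So $\|\xi-\xi^*\|_1\le\wt O(\epsilon k)$. By Lemma~\ref{lem:weights}(2), replacing $\pi_j$ by $\gamma_j\ell_j$ or by $\ell_j^\kappa$ has the same cost. That lemma also shows that at $y$, both the right side of \eqref{eq:dual} and the value of $M=H_\gamma^{-1}$ in the definition of $\Lambda$ are within $\wt O(\epsilon k)$ of $\Lambda(y)$. Since $\|\partial\|_\infty=O(\log N)$, all these errors together are at most $\tau$.

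For \eqref{eq:lower}, apply \eqref{eq:dual} at $z$ with the same $\gamma$. By Fact~\ref{fact:std}(3), its right side exceeds the one at $y$ by at least
\[
-2\sum_j\gamma_j\ell_j\partial_j-2\sum_i\sigma_i\big(\chi(v_i+\partial_i)-\chi(v_i)\big).
\]
Now use $\chi(v+\partial)-\chi(v)\le\chi'(v)\partial+\hub(\partial)$ and $e^{-\kappa\partial}-1\ge-\kappa\partial$.

For \eqref{eq:upper}, keep $M=H_\gamma^{-1}$ fixed. By convexity of $\chi$, its value rises by at most
\[
\frac1\kappa\sum_j\ell_j^\kappa\big(e^{-2\kappa\partial_j}-1\big)+\sum_i\sigma_i\big(e^{-2\chi'(v_i)\partial_i}-1\big).
\]
The wall rises by $\sum_jW_j(e^{-\kappa\partial_j}-1)$. Finally, $(e^{-q\partial}-1)/q$ increases with $q>0$, and every exponent $q$ here is at most $2\kappa$.
\end{proof}

\subsection{Sampling the weights}

The child's answer depends on $\wh\xi$, so we need a bound that is uniform over the possible answers.

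\begin{lemma}[Uniform sampling]\label{lem:sampling}
Let $K=\wt O(k)$ and $\mathcal Y=\{z\in\D:\sum_iw_i\min\{1,u_i(z)^2\}\le K\}$. Then $\|\wh\xi\|_1\le\wt O(k)$, and $|(\wh\xi-\xi)^\top v(z)|\le\tau$ for all $z\in\mathcal Y$ and for any one further fixed $z\in\D$.
\end{lemma}
\begin{proof}
We show that $v(\mathcal Y)$ has an $\epsilon$-net in $\ell_\infty$ whose size has logarithm $t=\wt O((K+1)/\epsilon^2)\le\wt O(kB^9)$. Bernstein's inequality then bounds the deviation on the net by $\wt O(\sqrt{kt/\beta}+t/\beta)$. Rounding to the net costs $\wt O(\epsilon k)$. Both are $o(\tau)$. The other two claims also follow from Bernstein's inequality.

We build nets for $v(2^{-q}\mathcal Y)$, for $q$ going from $O(\log N)$ down to $0$. The first net is $\{0\}$. Let $z\in2^{-q}\mathcal Y$, and let $\ov v$ be a point of the previous net within $\epsilon$ of $v(z/2)$. Then
\[
|u_j(z)|\le3e^{\ov v_j},\qquad 1+u_j(z)\ge e^{\ov v_j}/2,\qquad \sum_{i:\ov v_i>1}w_i\le K.
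\]
Fix weights $\gamma$ for $\ov v$ by Lemma~\ref{lem:weights}. The displayed bounds give $\|z\|_{H_\gamma}^2\le\wt O(K+1)$.

Now run the perceptron from $\ov z=0$. Let $\epsilon'=\epsilon/(16\sqrt\Gamma)$. While some row has $|\ov a_j^\top(z-\ov z)|>\epsilon'$, add $\pm(\epsilon'/3)H_\gamma^{-1}\ov a_j$ to $\ov z$, with the sign of the error. Since $\ell_j\le3$, this lowers $\|z-\ov z\|^2_{H_\gamma}$ by at least $\epsilon'^2/3$. So it stops after $\wt O((K+1)/\epsilon^2)$ steps, with $\|v(\ov z)-v(z)\|_\infty\le\epsilon$. The point $\ov z$ is determined by $\ov v$ and the list of rows and signs. This bounds the growth of the net at each of the $O(\log N)$ levels.
\end{proof}

\subsection{One step}

Let $G(y)=\theta g^\top y+E(y)+\Bar(y)$ and $\gap(y)=G(y)-\min_{\D}G$.

\begin{lemma}[One step]\label{lem:step}
Let $y$ be an iterate with $W\le O(k)$. The child satisfies the margin condition with $\Gamma'=O(\Gamma/\rho)$. If its answer is valid, then
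\[
G(y+\Delta/P)-G(y)\le O(\tau)-
\begin{cases}k/(B^2P)&\text{for the label \textsf{large}},\\ \rho\gap(y)/(8P)&\text{for the label \textsf{done}}.\end{cases}
\]
\end{lemma}
\begin{proof}
{\bf Margin.} Since $\gamma\le2\pi\le16\Gamma\xi/\rho$, we have
\[
H_\gamma\preceq O(1/\rho)\Big(\sum_iw_ia_i'a_i'^\top+\sum_j\xi_ja_j'a_j'^\top\Big).
\]
As $\ell_j\le3$, the matrix in parentheses has margin $O(\Gamma/\rho)$. By Fact~\ref{fact:std}(1), replacing $\xi$ by $\wh\xi$ changes it by a factor of at most $2$.

{\bf The exact model.} For a displacement $x$ write $\partial(x)=v(y+x)-v(y)$, and put
\[
m_0(x)=\theta g^\top x+E(y+x)-E(y)-\xi^\top\partial(x),\qquad J_0(x)=\sum_iw_i\hub(\partial_i(x)).
\]
The pair $(m_0,J_0)$ satisfies \eqref{eq:jensen} whenever $y+x\in\D$, for the same reason as before. We claim that if $u'(x)\ge-2\rho$ and Lemma~\ref{lem:sampling} covers $y+x$, then
\begin{equation}\label{eq:close}
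|m'(x)-m_0(x)|\le O(\rho)J_0(x)+O(\tau).
\end{equation}
Rounding $\xi$ costs $2\tau$. Using $\wt u$ in the new springs costs $O(\eta_k\|\wh\xi\|_1)\le\tau$. Flattening costs $O(\rho)J_0(x)$. By the curvature bound, shifting a provisional spring from $u_i$ to $\wt u_i$ costs
\[
O(\eta_k)w_i\min\{1,|\partial_i|\}\le\rho w_i\hub(\partial_i)+O(\eta_k^2w_i/\rho).
\]
Provisional springs have total weight $\wt O(\sqrt d)$, and $\wt O(\eta_k^2\sqrt d)=\wt O(B^{-20}\sqrt k)\le\tau$. This proves \eqref{eq:close}.

{\bf The parent gains what the child gains.} Apply \eqref{eq:upper} and Lemma~\ref{lem:scalar}(2) to the barrier, and convexity to $E$. This gives
\[
G(y+\Delta/P)-G(y)\le(2/P)\,m_0(\Delta/2)+\tau.
\]
By Lemma~\ref{lem:inv}(3) for the parent and the child, $y+\Delta/2\in\mathcal Y$. Use \eqref{eq:close} at $\Delta/2$, the bound $J_0\le O(J')$, and then \eqref{eq:jensen} for the child with $t=1/2$. Since $\rho=o(1)$, the negative terms in \eqref{eq:jensen} absorb the error terms, and
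\begin{equation}\label{eq:gain}
G(y+\Delta/P)-G(y)\le\big(m'(\Delta)-\rho J'(\Delta)\big)/P+O(\tau).
\end{equation}

{\bf The child can gain a fraction of the gap.} Let $y+x$ minimize $G$ on $\D$. This point is fixed before $\wh\xi$ is drawn. By \eqref{eq:lower}, $m_0(x)\le-\gap(y)+O(\rho)J_0(x)+\tau$. Take $t=\rho/2$, so that $u'(tx)\ge-\rho$. By \eqref{eq:close} and \eqref{eq:jensen},
\[
m'(tx)\le t\,m_0(x)-ctJ_0(x)-(c-O(\rho))J_0(tx)+O(\tau)\le-\rho\gap(y)/2+O(\tau).
\]
The child's tolerance is $(k/B^2)/B=\tau$. Definition~\ref{def:answer} and \eqref{eq:gain} finish the proof.
\end{proof}

\subsection{Path following}\label{sec:path}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Every call receives an instance, by Lemmas~\ref{lem:inv} and~\ref{lem:step}.

{\bf Leaves.} On the ball $\|y\|_H\le10\sqrt k$, the margin gives $\|u\|_\infty\le10\sqrt{\Gamma/B}=o(\rho)$. So $0.4\|y\|_H^2\le E(y)\le0.6\|y\|_H^2$ there. If $\wt\nu\ge3\sqrt k$, the step has $m\le-2.9k+0.7k$. Otherwise $m$ is positive on the boundary of the ball, so convexity gives $m^*\ge-\nu^2/1.6$. In that case $m(-x)\le-0.37\nu^2\le m^*/4$.

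{\bf The wall.} We have $W=(1\pm o(1))\wt W\pm N^{-10}$. So a step is taken only when $W\le5k$, and a return due to $\wt W$ has $W\ge3k$. A step lowers each $v_j$ by $O(\rho/P)$, so it at most doubles $W$. By Lemma~\ref{lem:size}, all iterates satisfy $u\ge-\rho-\rho^2$.

{\bf Stages.} Let $G_s$ be the function $G$ in stage $s$, and let $y_s$ be the iterate at the end of that stage. Put $G_0=E+\Bar$, $y_0=0$, and $F=m+\Bar$. Then
\[
G_{s+1}=(1-1/B)G_s+F/B.
\]
We claim that $y_s$ minimizes $G_s$ on $\D$ up to $\wt O(\tau)$. For $s=0$ this follows from $E\ge cJ$ and Lemma~\ref{lem:size}. A later stage starts with gap $N^{O(1)}$. By Lemma~\ref{lem:step}, \textsf{large} steps lower the gap, and $\log^{12}N$ \textsf{done} steps bring it down to $\wt O(\tau)$.

For any iterate $y$ of stage $s+1$ we therefore have
\[
G_{s+1}(y_s)-G_{s+1}(y)\le\wt O(\tau)+\big(F(y_s)-F(y)\big)/B.
\]
Sum this over the stages so far. The right side telescopes. On the left, each \textsf{large} step contributes at least $k/(2B^2P)$, and each of the $\wt O(B)$ other steps contributes at least $-O(\tau)$. Since $F(0)\le2N^{-10}$ and $B^2\tau=k/B$,
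\begin{equation}\label{eq:telescope}
F(y)\le-\mathrm{count}\cdot\frac k{2BP}+\wt O(k/B).
\end{equation}

{\bf Answers.} Lemma~\ref{lem:size} gives $m-\rho J\le F-W$. If $\mathrm{count}\ge4PB$ or $W\ge3k$, then \eqref{eq:telescope} shows that this is at most $-k$. After the last stage $1-\theta\le N^{-\log N}$, so the last $G_s$ and $F$ agree on $\D$ up to $N^{-10}$. Also $F\le m+2N^{-10}$ wherever $u\ge-\rho$. Hence $m(y)-\rho J(y)\le m^*+\wt O(\tau)\le m^*+k/B$.
\end{proof}

\subsection{The outer loop}

Let $\mathcal P\subset\R^d$ be a polytope given by $n$ constraints with slacks $s_j(\cdot)$. Half of them are copies of an objective constraint $h^\top y\ge\vartheta$. At an interior point $y$, scale the constraint vectors so that $u_j=a_j^\top x=s_j(y+x)/s_j(y)-1$. Thus $y+x\in\mathcal P$ exactly when $u\ge-1$. Define
\[
\psi(t)=\sum_{\sigma\in\mathcal S}\sigma\log(1+t/\sigma),\qquad \mathcal S=\{2^q/\rho:q\ge0\}\cap[0,N^3],\qquad \Phi=\max_{u(x)\ge-1}\avg_j\psi(u_j).
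\]
On $[-2,N^2]$ we have $\psi'=\Theta(\log N)$ and $-\psi''(t)\ge c/(1/\rho+|t|)$. We maintain $\Phi\le\log^4N$. This implies, for every feasible displacement,
\begin{equation}\label{eq:l1}
\avg_j|u_j|\le O(1+\Phi/\log N).
\end{equation}

\begin{lemma}[$\ell_1$ sampling]\label{lem:l1}
Take $\lambda$ from Fact~\ref{fact:lewis}, and let $p_j=\min\{1,(\lambda_j+d/n)\log^6N\}$. Independently let $X_j=1/p_j$ with probability $p_j$, and $X_j=0$ otherwise. Then $\sum_jX_j\le2n$, and $\wt O(d)$ of the $X_j$ are nonzero. For a fixed $T>0$ and a fixed $1$-Lipschitz $\phi$ with $\phi(0)=0$,
\[
\sup_{\|u(x)\|_1\le T}\Big|\sum_j(X_j-1)\phi(u_j)\Big|\le\rho T.
\]
\end{lemma}
\begin{proof}
The first two claims are Chernoff bounds. By symmetrization and contraction \cite[Theorem 4.12]{lt91}, each moment of the supremum is at most that of $4\sup_x|z^\top x|$. Here $z=\sum_{p_j<1}\pm X_ja_j$, with independent random signs. With $M=\sum_ia_ia_i^\top/\lambda_i$,
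\[
|z^\top x|=\Big|\sum_i\frac{z^\top M^{-1}a_i}{\lambda_i}\,u_i\Big|\le T\max_i\frac{|z^\top M^{-1}a_i|}{\lambda_i}.
\]
For fixed $i$, the quantity $z^\top M^{-1}a_i/\lambda_i$ is a sum of independent centered terms. Each is at most $O(\lambda_j/p_j)=O(\log^{-6}N)$ in size. The variance is at most $\log^{-6}N\cdot a_i^\top M^{-1}a_i/\lambda_i^2=O(\log^{-6}N)$. By Bernstein's inequality, moments of order $\Theta(\log N)$ of the maximum are $O(\log^{-5/2}N)$. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}[Maximizing the reward]\label{lem:reward}
If $\Phi\le\log^4N$, one root call finds $\wh x$ with $\wh u=u(\wh x)\ge-1$ and $\avg_j\psi(\wh u_j)\ge\Phi-O(\rho\Phi+\log N)$.
\end{lemma}
\begin{proof}
The root has a row $a_j/\sigma$ for each $j$ and each $\sigma\in\mathcal S$. All its springs have the form $-w\log(1+t)$. If $X_j>0$, row $a_j/\sigma$ gets a spring of weight $\frac dnX_j\sigma+1/\beta$. We also round the weights $\xi$ of Fact~\ref{fact:lewis} as in the construction of a child, and place them on the rows $\rho a_j$. By Fact~\ref{fact:std}(1), this gives the margin $\Gamma=4$.

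We check Definition~\ref{def:root}. If all root rows have value above $-1$ at a point, then $u>-1/\rho$ there, and \eqref{eq:l1} gives $\|u\|_1\le\wt O(n)$. For each $j$ choose $\sigma\in\mathcal S$ between $1/\rho+|u_j|$ and twice that number. Its spring contributes at least $\frac dnX_j(a_j^\top x)^2/(8(1/\rho+|u_j|))$ to the sum on the right of \eqref{eq:spread}. Lemma~\ref{lem:l1} with $\phi(t)=|t|$ gives
\[
\sum_j|a_j^\top x|\le2\sum_jX_j|a_j^\top x|,\qquad \frac dn\sum_jX_j(1/\rho+|u_j|)\le\wt O(d).
\]
Cauchy--Schwarz now proves \eqref{eq:spread}.

The root's constraint ``all rows are at least $-\rho$'' means $u\ge-1$, and its answer $\Delta$ has $u\ge-1-\rho$. On that region $m=-\frac dn\sum_jX_j\psi(u_j)\pm O(d\log N)$. Extend $\psi$ linearly below $-2$. Then Lemma~\ref{lem:l1} and \eqref{eq:l1} give
\[
m/d=-\avg_j\psi(u_j)\pm O(\rho\Phi+\log N),\qquad J/d\le O(\Phi+\log N).
\]
In particular $m-\rho J>-k_0$, so the label is \textsf{done}. Take $\wh x=\Delta/(1+\rho)$ and use the concavity of $\psi$.
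\end{proof}

A \emph{round} moves $y$ to $y+\rho\wh x$. It then raises $\vartheta$ by $\rho$ times the objective slack at the new point.

\begin{lemma}[Outer loop]\label{lem:outer}
A round keeps $y$ interior and preserves $\Phi\le\log^4N$. It multiplies $\max_{\mathcal P}h^\top z-\vartheta$ by at most $1-\Omega(\log^{-6}N)$.
\end{lemma}
\begin{proof}
No slack at $y$ shrinks by more than a factor $(1-\rho)^2$, so $y$ stays interior. Take a point of the new polytope that attains the new potential $\Phi^+$. Let $u$ and $u^+$ be its coordinates before and after the round. Then
\[
1+u_j^+\le\frac{1+u_j}{(1-\rho)(1+\rho\wh u_j)}.
\]
Let $\mu_j=2\psi(\frac{u_j+\wh u_j}2)-\psi(\wh u_j)$, so $\mu_j\ge\psi(u_j)$. We claim that
\begin{equation}\label{eq:rowwise}
\psi(u_j^+)\le\mu_j-c\max\{u_j,0\}+O(1/\rho).
\end{equation}
There are three cases.
\begin{itemize}
\item If $u_j\le4/\rho$, then $u_j^+\le u_j+O(1)$. So $\psi$ rises by $O(\log N)$.
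\item If $u_j>4/\rho$ and $\wh u_j\ge u_j/2$, then $1+u_j^+\le(1+u_j)/2$. So $\psi$ falls by $\Omega(u_j\log N)$.
\item If $u_j>4/\rho$ and $\wh u_j<u_j/2$, then $\psi$ rises by $O(\rho u_j\log N)=o(u_j)$. The bound on $\psi''$ gives $\mu_j\ge\psi(u_j)+\Omega(u_j)$.
\end{itemize}
This proves \eqref{eq:rowwise}. The midpoint is feasible, so Lemma~\ref{lem:reward} gives $\avg_j\mu_j\le\Phi+O(\rho\Phi+\log N)$. Also $\Phi^+\le O(\log N)(1+\avg_j\max\{u_j,0\})$. Averaging \eqref{eq:rowwise}, we get
\[
(1+c/\log N)\,\Phi^+\le(1+O(\rho))\Phi+O(\log^2N).
\]
Hence $\Phi^+\le\log^4N$.

Half of the constraints are the objective. By \eqref{eq:l1}, its slack at an optimal point is at most $O(\log^4N)$ times its slack at $y$. The threshold rises by at least $\rho/2$ times the latter.
\end{proof}

\section{Data structure}\label{sec:ds}

The goal of this section is the following theorem.

\begin{theorem}[Main data structure theorem]\label{thm:ds}
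The four operations and the construction of children can be implemented so that a root call takes time $\wh O(\min\{nd,\sqrt d\cdot\nnz\}+d^{\ov\omega})$. Here $\nnz\ge n$ counts the nonzero entries of the rows.
\end{theorem}

\subsection{Members}

A call is \emph{explicit} if $k\ge\sqrt d$. The root and every child of an explicit call are \emph{refreshed}. A refreshed call stores
\begin{itemize}
\item $Q=H$ and $Q^{-1}$;
\item the vectors $Q^{-1}a_i$ for its springs, which we call \emph{base} springs;
\item a pool of independent samples from $\N(0,Q^{-1})$, each of which is used once.
\end{itemize}
We write $Q_i$ for the rank-one term of base spring $i$ in $Q$. There are always $\wh O(d)$ springs.

A refreshed call that is not explicit starts an \emph{epoch}, and all its descendants share its members. The springs that they add are exactly the provisional ones. Explicit calls store $y$. Calls in an epoch store only $Qy$, from which $a_i^\top y$ is computed exactly in $O(d)$ time for a base spring.

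An epoch also keeps a growing set $S$ of base springs. It starts with those that were not flattened. A base spring joins $S$ when \textsc{Evaluate} finds $\wt u_i\ge\rho$ in some call. By Lemma~\ref{lem:inv}(3), at most $\wt O(\beta k)$ springs have $\wt u_i\ge\rho$ at an iterate of scale $k$. Summing over all iterates of the epoch gives $|S|=\wh O(\sqrt d)$. An instance has at most $\wt O(\beta\sqrt d)$ provisional springs.

Rows are only ever scaled down. So every matrix we use in a call has the form
\begin{equation}\label{eq:form}
Q-VV^\top+UU^\top,\qquad Q-VV^\top\succeq Q/N^{O(1)},
\end{equation}
where $Q^{-1}V$ is known and $U,V$ have at most $r=\wh O(\max\{k,\sqrt d\})$ columns. We put $D=\lceil B^{25}\sqrt{dk}\rceil$, so $r=\wh O(D)$.

\subsection{Sketching tools}

\begin{lemma}[Heavy hitters, cf.\ \cite{ccf02,blss20}]\label{lem:hh}
After $\wt O(nd)$ preprocessing, a row can be rescaled in time $\wt O(d)$. Given $z$, $t>0$, and $X\ge\sum_j\min\{1,(a_j^\top z/t)^2\}$, the set $\{j:|a_j^\top z|\ge t\}$ can be found in time $\wt O(n+dX)$. The queries may be adaptive.
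\end{lemma}
\begin{proof}
For each power of two up to the number of rows, keep $O(\log N)$ independent random hashings of the rows into that many buckets. Each bucket stores the sum of its rows with random signs. For a query use $\Theta(X)$ buckets, or multiply directly if there are not that many rows. With probability $0.9$, row $j$ shares its bucket with none of the at most $X$ other heavy rows, and the remaining rows contribute at most $t/4$. So medians estimate all values within $t/4$. Check exactly the at most $4X$ rows whose estimate is at least $3t/4$ in size. A correct answer does not depend on the hash functions, so we may compare with an execution that receives exact answers. This handles adaptivity.
\end{proof}

\begin{lemma}[Gaussian conditioning]\label{lem:cond}
Let $Z$ have independent columns from $\N(0,M^{-1})$. Let $Y=U^\top Z+\Xi$, where $\Xi$ has independent standard Gaussian entries, and let $\Sigma=I+U^\top M^{-1}U$. Then
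\[
Z=M^{-1}U\Sigma^{-1}Y+Z',
\]
where $Z'$ is independent of $Y$ and has independent columns from $\N(0,(M+UU^\top)^{-1})$.
\end{lemma}
\begin{proof}
The columns of $Y$ have covariance $\Sigma$, and those of $Z'$ are uncorrelated with them. The covariance of a column of $Z'$ is $M^{-1}-M^{-1}U\Sigma^{-1}U^\top M^{-1}$. Apply Woodbury's identity.
\end{proof}

\begin{lemma}[Sampler]\label{lem:sampler}
Let $H'$ have the form \eqref{eq:form}. From $2q+2r$ pool samples we can produce $q$ independent samples from $\N(0,H'^{-1})$, in time $\wh O((q+r)d^{\omega-1})$.
\end{lemma}
\begin{proof}
Let $M=Q-VV^\top$. Woodbury's identity gives
\begin{equation}\label{eq:woodbury}
M^{-1}=Q^{-1}+Q^{-1}V(I-V^\top Q^{-1}V)^{-1}V^\top Q^{-1}.
\end{equation}
The second term is known in factored form. Adding an independent Gaussian with that covariance turns a pool sample into a sample from $\N(0,M^{-1})$.

Take $2r$ such samples $Z$, and form $Y$ as in Lemma~\ref{lem:cond}. Compute from $Y$ a matrix $O$ with $r$ orthonormal columns and $YO=0$. Then $ZO=Z'O$. Given $Y$, this matrix has independent columns from $\N(0,H'^{-1})$. Each block costs $\wh O(\Tmat(r,d,r)+r^\omega)=\wh O(rd^{\omega-1})$.
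\end{proof}

\subsection{Correctness of \textsc{Evaluate} and of the child}

An explicit call takes $\wt y=y$. In an epoch, let $Q_{\rm rest}=\sum_{i\notin S}Q_i$, and compute $f=Q_{\rm rest}y=Qy-\sum_{i\in S}Q_iy$. With $D$ fresh pool samples put
\[
\wt y=\sum_{i\in S}Q^{-1}Q_iy+\frac1D\sum_{q=1}^Dz_qz_q^\top f.
\]
In both cases $\wt u_j=a_j^\top\wt y$ is computed on demand.

\begin{lemma}[\textsc{Evaluate}]\label{lem:eval}
We have $\|\wt u-u\|_\infty\le\eta_k$. There are $\wt O(n\sqrt{k/d})$ rows with $|\wt u_j|\ge\rho/2$, and they can be listed in time $\wh O(n\sqrt{dk})$. In an epoch, the child's linear term can be computed exactly in time $\wh O(d^{3/2})$.
\end{lemma}
\begin{proof}
Base springs outside $S$ have never been rescaled. So the Hessian of every earlier leaf of the epoch dominates $Q_{\rm rest}$. By Lemma~\ref{lem:inv}(3),
\[
\|f\|_{Q^{-1}}\le\|y\|_{Q_{\rm rest}}\le\wt O(\sqrt k).
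\]
The margin at the start of the epoch gives $\|a_j\|_{Q^{-1}}\le\wt O(1)$. By Fact~\ref{fact:std}(2), the error is $\wt O(\sqrt{k/D})\le\eta_k$. Moreover
\[
\sum_j\min\{1,(2\wt u_j/\rho)^2\}\le\wt O(\|u\|_1+n\eta_k^2)\le\wt O(n\sqrt{k/d}).
\]
Lemma~\ref{lem:hh} lists the rows, and we update $S$.

Consider a base spring that is still outside $S$. It has $|u_i|\le2\rho$ in each of the at most $L$ active calls of the epoch. So it is inside its quadratic zone and contributes $Q_iy$ to $\nabla m'(0)$. These contributions sum to $Qy-\sum_{i\in S}Q_iy$. For $i\in S$ the exact position is available in every active call. Provisional and new springs are positioned by $\wt u$, by definition. There are $\wh O(\sqrt d)$ springs of these last kinds.
\end{proof}

\subsection{Correctness of \textsc{Candidates} and \textsc{Leverage}}

For \textsc{Leverage}, draw $\wt O(\epsilon^{-2})$ samples $z_q\sim\N(0,H'^{-1})$ by Lemma~\ref{lem:sampler}, and average $(a_j^\top z_q)^2$. Fact~\ref{fact:std}(2) gives the accuracy.

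\begin{lemma}[\textsc{Candidates}]\label{lem:cand}
A valid candidate set of size $\wh O(n\sqrt{k/d})$ can be found in time $\wh O(n\sqrt{dk}+Dd^{\omega-1})$.
\end{lemma}
\begin{proof}
Let $M=H(\wt v)$. Then $H=M+UU^\top$, where $U$ has one column for each spring with $\wt v_i>1$. So $U$ has $r_0\le\wt O(\beta k)$ columns. If $r_0=0$, return the empty set. Otherwise draw $D$ samples $Z$ from $\N(0,M^{-1})$, and form $Y$ as in Lemma~\ref{lem:cond}. Since $r_0/D\le\wt O(B^{-5}\sqrt{k/d})$, the matrix $YY^\top/D$ is within a factor $2$ of $\Sigma$.

Let $\zeta$ be a standard Gaussian vector in the row space of $Y$. Then
\[
z:=Z\zeta/\sqrt D=z_1+z_2,\qquad z_1=M^{-1}U\Sigma^{-1}Y\zeta/\sqrt D,\qquad z_2=Z'\zeta/\sqrt D.
\]
Given $Y$ and $\zeta$, the vector $z_2$ is Gaussian with covariance $\|\zeta\|_2^2H^{-1}/D$. The margin gives $|a_j^\top z_2|\le\wt O(\sqrt{r_0/D})\le0.1$ for all $j$.

Given $Y$, the vector $z_1$ is Gaussian with covariance within a factor $2$ of $M^{-1}-H^{-1}$. If $\|a_j\|^2_{M^{-1}}\ge3\Gamma$, then $a_j^\top z_1$ has variance at least $1$. So $|a_j^\top z|\ge1/2$ with probability at least $1/3$.

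Since $\tr(M(M^{-1}-H^{-1}))\le r_0$, we have $\|z_1\|_M^2\le\wt O(r_0)$. By Lemma~\ref{lem:inv}(2),
\[
\sum_j\min\{1,4(a_j^\top z)^2\}\le\wt O(n\sqrt{r_0/d}+nr_0/D)=\wh O(n\sqrt{k/d}).
\]
Query Lemma~\ref{lem:hh} with threshold $1/2$, and take the union over $O(\log N)$ repetitions.
\end{proof}

\subsection{Correctness of \textsc{Newton}}

\begin{lemma}[\textsc{Newton}]\label{lem:newton}
At a leaf we can compute $\wt\nu$ and $Qx$ as specified, in time $\wh O(Dd^{\omega-1})$.
\end{lemma}
\begin{proof}
Samples from $\N(0,H^{-1})$ give $\wt\nu$. Write $H=M+UU^\top$, where $M=Q-VV^\top$ and $U$ holds the provisional springs. Put
\[
\Sigma=I+U^\top M^{-1}U,\qquad \phi^*=U^\top H^{-1}g,\qquad C=Q^{-1/2}U.
\]
The margin and the bound on the provisional weight give $\|C\|_F^2\le\wt O(\sqrt d)$. For a vector $\phi$, let $x=M^{-1}(g-U\phi)$. Then $Qx=g-U\phi+VV^\top x$ is computable from $Q^{-1}V$. Also
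\[
Hx-g=Up,\qquad\text{where}\quad p=U^\top x-\phi=\Sigma(\phi^*-\phi).
\]
Thus $\|x-H^{-1}g\|_H\le\|p\|_2$, and it suffices to make $p$ small.

Estimate $M^{-1}$ by \eqref{eq:woodbury}, keeping the second term exact and replacing the first by the covariance of $D$ pool samples. One such estimate gives a matrix $\wh\Sigma=\Sigma-C^\top\mathcal EC$. Here $\|\mathcal E\|\le1/10$, because $D\ge B^{23}\sqrt d$ and $C$ has rank $\wt O(\beta\sqrt d)$. Starting from $\phi_0=0$, iterate
\[
\phi_{t+1}=\phi_t+\wh\Sigma^{-1}\wt p_t,
\]
where $\wt p_t=p_t+C^\top e_t$ is the value of $p_t$ under a \emph{fresh} estimate of $M^{-1}$. We have
\[
\|g-U\phi_t\|_{Q^{-1}}\le\|g-U\phi^*\|_{M^{-1}}+\|C\Sigma^{-1}p_t\|_2\le\nu+\|p_t\|_2.
\]
So Fact~\ref{fact:std}(2) gives $|a^\top e_t|\le\wt O(\|a\|_2(\nu+\|p_t\|_2)/\sqrt D)$ for every $a$ fixed in advance.

Let $T=-\mathcal EC\wh\Sigma^{-1}C^\top$. Since $\wh\Sigma\succeq0.9\,C^\top C$, we have $\|T\|\le1/9$. The identity $(I-\Sigma\wh\Sigma^{-1})C^\top=C^\top T$ yields
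\[
p_t=-C^\top T^{t-1}\mathcal EC\wh\Sigma^{-1}p_0-\sum_{s<t}C^\top T^{t-1-s}(I-T)e_s.
\]
The matrix $T$ is independent of the fresh samples. Apply the bound on $e_s$ to each coordinate of each term, and use $\wt O(\|C\|_F/\sqrt D)\le10^{-3}$. This gives
\[
\|p_t\|_2\le N^{O(1)}9^{-t}\nu+10^{-3}\sum_{s<t}9^{-(t-1-s)}(\nu+\|p_s\|_2).
\]
By induction $\|p_t\|_2\le(N^{O(1)}2^{-t}+0.002)\nu$. So $O(\log N)$ iterations suffice.
\end{proof}

\subsection{Running time}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
A call of scale $k$ performs $\wh O(1)$ operations of each kind, and there are $\wt O(\sqrt{d/k})$ such calls.

{\bf Rows.} Queries, estimates for listed and candidate rows, and rescalings cost $\wh O(n\sqrt{dk})$ per call. Rescalings are undone when the child returns. The total is $\wh O(nd)$. Alternatively, omit Lemma~\ref{lem:hh}, store the scale factors, and multiply by the whole matrix. This costs $\wh O(\nnz)$ per call and $\wh O(\sqrt d\cdot\nnz)$ in total.

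{\bf Samples.} A call uses $\wh O(\sqrt{dk})$ samples and spends $\wh O(\sqrt{dk}\cdot d^{\omega-1})$ on them. The total time is $\wh O(d^\omega)$. The whole subtree of a call also uses $\wh O(\sqrt{dk})$ samples. So an explicit call can fill its children's pools by Lemma~\ref{lem:sampler} within the same bounds. This loses only a constant factor in samples at each level. The root creates its members and $\wh O(d)$ samples in time $\wh O(d^\omega)$.

{\bf Refreshing.} In an explicit call, the child's Hessian differs from $H$ in $\wh O(k)$ springs. Woodbury's identity gives the child's inverse and the vectors $Q^{-1}a_i$ in time $\wh O(\Tmat(d,d,k))$. This also pays for the child's linear term and for converting $Q\Delta$ to $\Delta$. For $k=d^{\,t}$ with $1/2\le t\le1$, the total over the calls of that scale has exponent $(1-t)/2+\omega(1,t,1)$. This function of $t$ is convex \cite{lr83}. On $[\min\{\alpha,1/2\},1]$ it is bounded by its values at the endpoints, and these are at most $\ov\omega$.
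\end{proof}

\section{Combining data structure with optimization}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Scale so that $R=1$, $\|c\|_\infty\le1$, and $\|A\|_1\le1$. Feasibility gives $\|b\|_1\le1$. It suffices to achieve absolute error $\delta$ in both inequalities. (If $c=0$ or $A=0$, the corresponding inequality is trivial.)

{\bf Step 1: a bounded dual.} Obtain $\wt c$ by adding to each $c_j$ an independent uniform number in $[0,\delta/10]$. Let $M=4/\delta$ and
\[
\Psi(x)=\wt c^\top x+M\|Ax-b\|_1,\qquad \Psi^*=\min_{x\ge0,\ \|x\|_1\le1}\Psi(x)\le\OPT+\delta/10.
\]
Any $x\ge0$ with $\|x\|_1\le2$ and $\Psi(x)\le\Psi^*+\delta/2$ has $c^\top x\le\OPT+\delta$ and $M\|Ax-b\|_1\le4$. So such an $x$ is a valid output. Let $A_j$ be the $j$-th column of $A$. By duality,
\[
\Psi^*=\max\big\{b^\top y-z:\ \|y\|_\infty\le M,\ \ 0\le z\le4M,\ \ s_j:=\wt c_j-A_j^\top y+z\ge0\ \ \forall j\big\}.
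\]
The bound $z\le4M$ is inactive at an optimum.

{\bf Step 2: solving the dual.} Add the constraint $b^\top y-z\ge-6M$, repeated as many times as there are other constraints. Start at $(y,z)=(0,2M)$. No slack on the polytope exceeds four times its starting value, so $\Phi=O(\log N)$. Let $\delta'=(\delta/(60n))^C$ for a large constant $C$. By Lemma~\ref{lem:outer}, $\wt O(\log(n/\delta))$ rounds give a feasible $(y,z)$ of value at least $\Psi^*-\delta'^2$.

The repeated row is stored once, and its copies are merged when we apply Fact~\ref{fact:lewis}. By Theorem~\ref{thm:ds}, each round costs $\wh O(\min\{nd,\sqrt d\cdot\nnz(A)\}+d^{\ov\omega})$.

{\bf Step 3: recovering a primal solution.} Let $I=\{j:s_j\le\delta'\}$, and let $x^*$ minimize $\Psi$. Weak duality gives $\sum_jx_j^*s_j\le\delta'^2$. So $x^*$ has mass at most $\delta'$ outside $I$. Deleting this mass raises $\Psi$ by at most $(M+2)\delta'$.

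We claim that $|I|<4(d+1)$. Cover the box containing $(y,z)$ by a grid of spacing $\delta'$ with at most $(8M/\delta')^{d+1}$ points. At the nearest grid point, every $j\in I$ has $|s_j|\le3\delta'$. For a fixed grid point these events are independent, each of probability at most $60\delta'/\delta$. So the claim fails with probability at most
\[
\big((8M/\delta')\,(60n\delta'/\delta)^4\big)^{d+1},
\]
which is negligible for large $C$.

It remains to minimize $\wt c_I^\top x+M\mathbf 1^\top(p+q)$ over nonnegative variables subject to
\[
A_Ix-p+q=b,\qquad \mathbf 1^\top x+x_0=1,\qquad \mathbf 1^\top(p+q)+p_0=2.
\]
This program has $O(d)$ variables, no redundant constraints, and $\ell_1$ radius $3$. Apply Fact~\ref{fact:square} with accuracy $\delta'$, restarting whenever a run exceeds twice its expected time bound. This takes time $\wh O(d^{\ov\omega})\log(n/\delta)$. The resulting $x$ has $\|x\|_1\le2$ and $\Psi(x)\le\Psi^*+O(dM\delta')\le\Psi^*+\delta/2$.

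The total time is $B^{O(1)}(\min\{nd,\sqrt d\cdot\nnz(A)\}+d^{\ov\omega})\log(n/\delta)$, where the exponent of $B$ is an absolute constant. Choosing $\varepsilon_0$ to be a small multiple of $\varepsilon$ proves the theorem.
\end{proof}

\end{document}
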